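# Free energy and condensation of heteronuclear bound states in a dilute Fermi gas of two atomic species: a rigorous approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider fermionic atoms of two species whose mutual attraction supports a diatomic bound state. Starting from the many-body Schrödinger Hamiltonian, we determine the free energy in the thermodynamic limit through second order in the density by proving matching upper and lower bounds. The result holds for any masses, any population imbalance, and all temperatures up to a fixed multiple of the degeneracy temperature. The potentials have finite range, and the repulsion between like atoms must exceed a threshold fixed by the two-body problem. The coupling constants are the exact atom–dimer and dimer–dimer scattering amplitudes. We also obtain the condensate density of the bound states, in the sense of pair coherence over distances much greater than the interatomic spacing.

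*Keywords:* ultracold gases, Bose–Fermi mixtures, heteronuclear bound states, free energy, rigorous results

## 1. Introduction

Mixtures of ultracold fermionic atoms make it possible to study molecules and their constituents in one quantum gas. Heteronuclear ⁶Li–⁴⁰K molecules have been produced [1], and a ⁶Li–¹⁷³Yb mixture has been cooled to degeneracy [2]. When one fermionic component is in excess, the molecules and the remaining atoms are observed to behave as a Bose–Fermi mixture [3].

Peletminskii, Peletminskii and Slyusarenko [4] described condensed heteronuclear bound states in equilibrium with fermionic atoms. They combined an approximate second quantization of the bound states with the Bogoliubov model, and found the ground state energy and an equation for the condensate density. Their coupling constants are of first order in the atomic potentials and omit the exchange of atoms between colliding particles. They left the effect of temperature as a further problem.

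For zero-range forces, the exact atom–dimer and dimer–dimer scattering lengths follow from the three- and four-body problems [5, 6]. They have been introduced into many-body theory by diagrammatic and functional integral methods [7, 8]. At zero temperature, formal expansions reach the Lee–Huang–Yang term for equal populations [9] and the order $n^{7/3}$ for unequal ones [10]. These calculations assume the structure of the equilibrium state and do not bound the remainder.

For structureless particles, the leading interaction term is known rigorously both at zero temperature [11, 12] and at positive temperature [13, 14]. Less is known when the particles bind. The molecular limit of Coulomb systems [15] gives a classical ideal gas of bound states. The Gross–Pitaevskii theory of fermion pairs has been derived from the BCS functional [16]. Recently, Goto [17] proved stability and the existence of the thermodynamic limit for equal-mass fermions with point interactions, and found the leading low-density ground state energy for equal populations.

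In this paper we derive the second-order free energy of the mixture of bound states and excess atoms from the atomic Hamiltonian, at zero and positive temperature. The formula is the one suggested by [7–10, 13]. To our knowledge it has not been proved before.

Several ideas come from earlier work. We replace an interaction by a soft one, following Dyson [11], and retain the low-momentum kinetic energy, following [12]. The use of relative entropy is due to Seiringer [13]. The main additional ingredients are a pointwise positive energy density for a gas with bound states and a Dyson-type inequality for collisions of composite particles.

## 2. Microscopic Hamiltonian and exact coupling constants

We put $\hbar=k_B=1$ and fix a microscopic unit of length. Spin-polarized fermions of masses $m_1,m_2$ and coordinates $x_i,y_j$ move on a three-dimensional torus of volume $\mathcal V=L^3$. The index $\alpha$ runs over all atoms, and $N=N_1+N_2$. The Hamiltonian is

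$$H=-\sum_\alpha\frac{\Delta_\alpha}{2m_\alpha}+V,\qquad V=\sum_{i,j}\nu_{12}(x_i-y_j)+\sum_{i<i'}\nu_{11}(x_i-x_{i'})+\sum_{j<j'}\nu_{22}(y_j-y_{j'}).\tag{1}$$

All potentials are bounded, radial and compactly supported. Let $M=m_1+m_2$ and $m_*=m_1m_2/M$. We assume that $h=-\Delta/2m_*+\nu_{12}$ has lowest eigenvalue $-E_b<0$, with normalized eigenfunction $\phi>0$. Excited bound states are allowed. For like atoms we assume

$$\nu_{11}(x),\ \nu_{22}(x)\ \ge\ \Lambda\,\mathbf 1(|x|\le R_1).\tag{2}$$

The positive constants $\Lambda,R_1$ depend only on $m_1,m_2,\nu_{12}$ and are chosen in section 3. Some condition of this kind is needed. If $\nu_{11}=\nu_{22}=0$ and $\int\nu_{12}<0$, two Slater determinants in a fixed large box have energy of order $-N^2$.

**Coupling constants.** Put $K=H+E_bN_2$. In the three- and four-atom problems in free space, with the centre of mass removed, define

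$$F_\infty^{ad}=\frac{\phi(x_1-y_1)-\phi(x_2-y_1)}{\sqrt2},\qquad F_\infty^{dd}=\frac{\phi(x_1-y_1)\phi(x_2-y_2)-\phi(x_1-y_2)\phi(x_2-y_1)}{\sqrt2}.\tag{3}$$

The functions $KF_\infty$ decay exponentially. For compactly supported $\xi\in H^1$, antisymmetric in like atoms, we may therefore set

$$Q(cF_\infty+\xi)=|c|^2\langle F_\infty,KF_\infty\rangle+2\,{\rm Re}\langle\xi,cKF_\infty\rangle+\langle\xi,K\xi\rangle .\tag{4}$$

The zero-energy variational principle [18] defines the scattering lengths:

$$g_{ad}=\frac{2\pi(m_1+M)}{m_1M}\,a_{ad}=\inf_\xi Q(F^{ad}_\infty+\xi),\qquad g_{dd}=\frac{4\pi}{M}\,a_{dd}=\inf_\xi Q(F^{dd}_\infty+\xi).\tag{5}$$

We show below that both infima are nonnegative.

**Free energy.** Let $n=n_1\ge n_2\ge0$, and put $n_b=n_2$, $n_f=n_1-n_2$. Either species may be the heavier one. Define

$$f_L=\mathcal V^{-1}\inf_\Gamma\mathcal F(\Gamma),\qquad \mathcal F(\Gamma)={\rm Tr}\,H\Gamma-TS(\Gamma),\tag{6}$$

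where $\Gamma$ runs over Fock space density matrices of finite kinetic energy with $\langle N_1\rangle=n_1\mathcal V$ and $\langle N_2\rangle=n_2\mathcal V$.

Let $f_0(T)$ be the total free energy density of two ideal gases: fermions of mass $m_1$ and density $n_f$, and bosons of mass $M$ and density $n_b$. Let $\gamma_T(p)$ be the thermal occupation numbers of the ideal bosons. Their condensate density is

$$n_0=\big[n_b-\zeta(3/2)(MT/2\pi)^{3/2}\big]_+ .$$

To describe coherence, let $\phi_D$ be the normalized Dirichlet ground state of $h$ in the ball of radius $2\ln^2n$. It differs from $\phi$ by less than any power of $n$. In terms of the atomic field operators $\chi_1,\chi_2$, put

$$\eta(X)=\int dr\,\phi_D(r)\,\chi_2\Big(X-\frac{m_1r}{M}\Big)\chi_1\Big(X+\frac{m_2r}{M}\Big),\qquad \mathcal G(X)=\frac1{\mathcal V}\int dZ\,\langle\eta^\dagger(Z)\eta(Z+X)\rangle .\tag{7}$$

**Theorem.** *Assume (2) and fix $\tau<\infty$. Let first $L\to\infty$ and then $n\to0$. Uniformly for $0\le n_2\le n$ and $0\le T\le\tau n^{2/3}$, both $\liminf f_L$ and $\limsup f_L$ equal*

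$$f=-E_bn_b+f_0(T)+g_{ad}\,n_fn_b+\frac{g_{dd}}2\big(2n_b^2-n_0^2\big)+o(n^2).\tag{8}$$

*Moreover, every state admitted in (6) whose free energy density is within $O(n^2)$ of the minimum satisfies*

$$\mathcal G(X)=n_0+\int\frac{dp}{(2\pi)^3}\,e^{ipX}\gamma_T(p)+o(n),\qquad |X|\le n^{-2/5}.\tag{9}$$

The integral in (9) is $o(n)$ when $|X|\gg n^{-1/3}$. Thus $\mathcal G$ has a plateau of height $n_0$.

Throughout the proof, $s=\ln^2n$. A quantity is *negligible* if it is smaller than every power of $n$, as $e^{-cs}$ is. The constants $c,C>0$ do not depend on $n,n_2,T,L$, and $L$ is always large enough for the given parameters. Estimates written for wave functions extend to mixed states by linearity.

## 3. Positive energy density and separation of the bound states

**Energy density.** We complete the square in the kinetic energy with a vector field, as in the usual proof of Hardy's inequality. The field $\omega=\nabla\phi/\phi$ is bounded, because $\phi$ is positive, continuously differentiable and of Yukawa form at large distances. It obeys ${\rm div}\,\omega+\omega^2=2m_*(\nu_{12}+E_b)$.

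Let $d_\alpha$ be the distance from atom $\alpha$ to the nearest like atom. Let $\sigma$ be smooth and nonincreasing, equal to 1 on $[0,30]$ and to 0 beyond 60. With small constants $\gamma,\beta>0$, put

$$\theta_{ij}=\Big[1-e^{-\gamma(\min\{d_i,d_j,s\}-4|x_i-y_j|)}\Big]_+,\qquad B_\alpha=\beta\,\sigma(d_\alpha/s)\,\frac{d_\alpha\nabla_\alpha d_\alpha}{(1+d_\alpha^2)^2}.\tag{10}$$

Call a pair $(i,j)$ *active* if $\theta_{ij}>0$. By the triangle inequality, active pairs are disjoint. Write $\theta_j=\sum_i\theta_{ij}$, and define

$$\begin{aligned}A_i&=2m_1B_i+\sum_j\theta_{ij}\big[\omega(x_i-y_j)+2m_1B_j\big],\\ A_j&=2m_2B_j+\sum_i\theta_{ij}\big[-\omega(x_i-y_j)+2m_2B_i\big].\end{aligned}\tag{11}$$

With $D_\alpha=\nabla_\alpha-A_\alpha$, and with divergences taken pointwise, set

$$U=V+E_bN_2+n^{10}N-\sum_\alpha\frac{{\rm div}_\alpha A_\alpha+A_\alpha^2}{2m_\alpha},\qquad \mathcal E(\Psi)=\sum_\alpha\frac{|D_\alpha\Psi|^2}{2m_\alpha}+U|\Psi|^2.\tag{12}$$

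As a function of its own coordinate, $A_\alpha$ jumps only where the nearest like atom changes. The normal component of $B_\alpha$ jumps downwards there, so the singular part of the divergence is negative. Integration by parts gives

$$\langle\Psi,(K+n^{10}N)\Psi\rangle\ \ge\ E:=\int\mathcal E(\Psi).\tag{13}$$

Equality holds if there are at most two atoms of each species. If a configuration splits into groups more than $60s$ apart, then $A_\alpha$ depends only on the group of $\alpha$, and $U$ is additive over the groups.

We now show that $U$ is positive. An active pair contributes to the last sum in $U$ the amount

$$\theta(\nu_{12}+E_b)-\frac{\theta(1-\theta)\omega^2}{2m_*}+{\rm div}B_i+{\rm div}B_j+O\big((\gamma+\beta)(1-\theta)+B_i^2+B_j^2\big).$$

Here we used $|\nabla_i\theta|,|\nabla_j\theta|\le5\gamma(1-\theta)$. We also used that the cross terms of $\omega$ and $B$ add up to $2\theta(1-\theta)\,\omega\cdot(B_i-B_j)$. Furthermore,

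$$-{\rm div}B\ge\beta\sigma\,\frac{d^2-3}{(1+d^2)^3},\qquad B^2\le\frac{\beta^2\sigma}{(1+d^2)^3}.$$

Hence, for $\gamma,\beta$ small in terms of $m_1,m_2,\nu_{12}$,

$$U\ge V_{\rm like}+\sum_{i,j}(1-\theta_{ij})\nu_{12}(x_i-y_j)+\frac{E_b}2\sum_j(1-\theta_j)+\beta\sum_\alpha\sigma\,\frac{d_\alpha^2-4}{(1+d_\alpha^2)^3}+n^{10}N,\tag{14}$$

where $V_{\rm like}$ is the interaction of like atoms.

Let $W$ count the pairs of like atoms within unit distance. For weights $0\le v_\alpha\le1$ and $t\ge1$,

$$\sum_\alpha v_\alpha\,\#\{\text{atoms within }t\text{ of }\alpha\}\le Ct^3\Big(\sum_\alpha v_\alpha+W\Big).\tag{15}$$

To see this, use cubes of diameter at most one. A cube with $k\ge3$ atoms contains at least $ck^2$ like pairs. So the total weight $v$ in one cube, times the number of atoms in another, is at most $2v$ plus $C$ times the number of like pairs in the two cubes. Summation gives (15).

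On the support of $\nu_{12}$ we have $1-\theta_{ij}\le C(v_i+v_j)$, where $v_\alpha=e^{-\gamma\min\{d_\alpha,s\}}$. By (15), the second term of (14) is at least $-C(\sum_\alpha v_\alpha+W)$.

Choose $R_1\ge3$ so large that $Ce^{-\gamma d}\le\frac\beta2(d^2-4)(1+d^2)^{-3}$ for $d\ge R_1$. Then choose $\Lambda$ so large that $V_{\rm like}$ dominates $CW$ and all negative terms with $d_\alpha\le R_1$. The term $n^{10}N$ dominates $Ce^{-\gamma s}N$ for small $n$. This fixes the constants in (2) and gives, for every configuration,

$$U\ge c\Big[W+\sum_j(1-\theta_j)+\sum_\alpha\frac{\sigma(d_\alpha/s)}{(1+d_\alpha)^4}+n^{10}N\Big].\tag{16}$$

In particular, $\sum B_\alpha^2\le CU$ and $\sum|B_\alpha|\le CsU$.

**A single pair.** For an isolated pair, $\theta=\theta^0(r)$ and $U=U_0(r)+2n^{10}$, with $|U_0|\le C(1-\theta^0)$. Over any ball of radius at least $s$, without boundary conditions,

$$\int\frac{|\nabla\psi|^2}{2m_*}+(\nu_{12}+E_b)|\psi|^2=\int\frac{|\nabla\psi-\theta^0\omega\psi|^2}{2m_*}+U_0|\psi|^2.\tag{17}$$

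Let $q(\psi)$ be this form on $|r|<s$, plus $2n^{10}\|\psi\|^2$. Then $q(\psi)\ge cn^{10}\|\psi\|^2$ and $q(\phi)\le Cn^{10}$. The second eigenvalue of $q$ is at least $c$. This follows from the spectral gap of $h$ by IMS localization into $|r|<s/2$ and $|r|>s/4$.

Thus $\phi$ is close to the lowest eigenfunction of $q$. The part $\psi_\perp$ of $\psi$ orthogonal to $\phi$ therefore obeys

$$\|\psi_\perp\|^2\le Cq(\psi_\perp)\le Cq(\psi)+Cn^{10}\|\psi\|^2\le Cq(\psi).\tag{18}$$

**Collisions.** Consider either of the systems in (3), and let $\mathsf d$ be the diameter of a configuration. The *channel* consists of the configurations in which each atom of species 2 is closer than $s$ to its own partner of species 1. For $\mathsf d\gg s$ the pairing is unique, and the channel has two components related by antisymmetry. We then denote by $z$ the vector between the centres of mass of the two colliding particles.

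For $\mathsf d\ge s^2/16$, both $DF_\infty$ and $(U-n^{10}N)F_\infty$ are negligible. Indeed, each term of (3) is negligible unless its pairs have size below $s/8$, and then $B=0$ and $1-\theta$ is negligible.

Take $s^2\le t\le s^3$ and $F=cF_\infty+\xi$, with $\xi$ supported in $\mathsf d\le t/2$. Insert into $\langle F_\infty,KF_\infty\rangle$ a cutoff between $t/2$ and $t$, and use the equality case of (13). This gives

$$Q(F)=\int_{\mathsf d<t}\big[\mathcal E(F)-n^{10}N|F|^2\big]+\text{negligible}\cdot|c|^2.\tag{19}$$

Fixing $\xi$ and letting $n\to0$ shows that $g_{ad},g_{dd}\ge0$.

The lower bound will use the lengths

$$R=\ell/s\ \ll\ \ell=n^{-1/3+0.05}\ \ll\ b=n^{-1/3+0.02}\ \ll\ \lambda=n^{-1/3+0.01}\tag{20}$$

and the shell $\mathcal S=\{R/2<|z|<R\}$. Define a weight $w$ as follows. It equals 1 for $\mathsf d\le s^3$. It equals $\min\{1,\ell/z^2\}$ in the channel for $\mathsf d>s^3$ and $|z|<R$. It vanishes elsewhere. We claim that every antisymmetric $\psi\in H^1_{\rm loc}$ satisfies

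$$E_w:=\int w\,\mathcal E(\psi)\ \ge\ \frac{g-o(1)}{|\mathcal S|}\int_{{\rm channel},\ z\in\mathcal S}|\psi|^2,\tag{21}$$

where $g$ is $g_{ad}$ or $g_{dd}$.

For $t=2^{-k}R\ge s^2$, let $\Sigma_t$ be the part of the channel with $t/8<|z|<t$, and let $E_t=\int_{\Sigma_t}\mathcal E(\psi)$. On $\Sigma_t$ the energy density contains the free kinetic energy in $z$ and the internal densities (17). Apply (18) in the internal variables and Poincaré's inequality in $z$. We obtain a constant $c_t$ with

$$\int_{\Sigma_t}|\psi-c_tF_\infty|^2\le Ct^2E_t.\tag{22}$$

By antisymmetry, $c_t$ is the same on both components. The negligible exchange term of $F_\infty$ is absorbed using $U\ge cn^{10}$.

Consecutive shells overlap, so $|c_t-c_{t/2}|^2\le C(E_t+E_{t/2})/t$. We have $tw\ge s$ on $\Sigma_t$, and there are at most $C\sqrt s$ shells. The Cauchy–Schwarz inequality therefore gives, for each $t$,

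$$\Big(\frac1{|\mathcal S|}\int_{{\rm channel},\ z\in\mathcal S}|\psi|^2\Big)^{1/2}\le|c_t|+Cs^{-1/4}E_w^{1/2}.\tag{23}$$

The regions $t/16<\mathsf d<2t$ with $s^2\le t\le s^3/2$ have bounded overlap. One of them carries energy at most $CE_w/\ln s$, and we fix that $t$. Put $F=\chi\psi+(1-\chi)c_tF_\infty$, where $\chi$ falls from 1 to 0 as $\mathsf d$ goes from $t/4$ to $t/2$.

In this transition region, (22) controls $\psi-c_tF_\infty$ within the channel. Outside the channel some $\theta_j$ vanishes, so $U\ge c$, while $F_\infty$ is negligible. Hence (5) and (19) yield

$$g|c_t|^2\le(1+C/\ln s)\,E_w+o(1)|c_t|^2 .$$

Together with (23), this proves (21).

**Bound states as particles.** Representations of composite particles in an enlarged state space go back to Girardeau [19]. We use the following local isometry. Put

$$\vartheta_{ij}=\frac\pi2\,\sigma_1\Big(\frac{|x_i-y_j|}s\Big)\,\sigma_2\Big(\frac{\min\{d_i,d_j\}}s\Big),$$

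where $\sigma_1$ falls smoothly from 1 to 0 on $[1,2]$, and $\sigma_2$ rises from 0 to 1 on $[6,8]$. Pairs with $\vartheta_{ij}>0$ are disjoint. For each set $\mathcal M$ of disjoint pairs, define

$$\Phi_{\mathcal M}=e_{\mathcal M}\Psi,\qquad e_{\mathcal M}=\prod_{(i,j)\in\mathcal M}\sin\vartheta_{ij}\prod_{(i,j)\notin\mathcal M}\cos\vartheta_{ij}.\tag{24}$$

Then $\sum e_{\mathcal M}^2=1$ and $\sum|\nabla e_{\mathcal M}|^2=\sum|\nabla\vartheta_{ij}|^2$.

The pairs in $\mathcal M$ are called *dimers*. The function $\Phi_{\mathcal M}$ is symmetric in the dimers and antisymmetric in the unpaired atoms of each species. Identify the sets $\mathcal M$ of equal size by permutations. Then $\Psi\mapsto\Phi$ is an isometry into the Fock space of two fermionic species and of bosons with an internal coordinate $|r|<2s$.

A *particle* $q$ is a dimer, located at its centre of mass, or an unpaired atom. Let $m_q$ be its mass and $\varrho_q$ its distance to the nearest other particle. By construction, $\Phi$ vanishes whenever a dimer has $\varrho_q<1$.

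Call a pair *regular* if it is active and $d_i,d_j>30s$. Near such a configuration $\vartheta_{ij}=\pi/2$. Let $N_*$ count the atoms of species 2 outside regular pairs. By (16), $N_*\le Cs^4U$. Each of the following is at most $CN_*$:

- the sum $\sum|\nabla e_{\mathcal M}|^2$;
- the number of unpaired atoms that are of species 2 or belong to an active pair;
- the number of dimers with $|r|\ge s$.

For a dimer put $D_q=D_i+D_j$ and $D_r=(m_2D_i-m_1D_j)/M$. With $u_q=\min\{1,\ell/\varrho_q^2\}$, define

$$I=\sum_{\mathcal M}\int e_{\mathcal M}^2\Big[\sum_qu_q\frac{|D_q\Psi|^2}{2m_q}+\sum_{\rm dimers}\frac{|D_r\Psi|^2}{2m_*}\Big]+\int U|\Psi|^2.\tag{25}$$

If $u_q<1$, the particle is isolated and $e_{\mathcal M}D_q\Psi=\nabla_q\Phi_{\mathcal M}$. Hence

$$E=\sum_q\int(1-u_q)\frac{|\nabla_q\Phi|^2}{2m_q}+I.\tag{26}$$

In general, $\nabla_q\Phi_{\mathcal M}-e_{\mathcal M}D_q\Psi=(\nabla_qe_{\mathcal M}+e_{\mathcal M}A_q)\Psi$, and the terms with $\omega$ cancel in $A_q=A_i+A_j$ for a dimer. The squares of these differences therefore sum to at most $Cs^4U|\Psi|^2$. For a dimer we also have $D_r=\nabla_r-\theta^0\omega+O(|B_i|+|B_j|)$, so (17) applies to its internal motion. Let $h_D\ge0$ be the Dirichlet operator $h+E_b$ on $|r|<2s$. We obtain

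$$\sum_q\int u_q|\nabla_q\Phi|^2+\Big\langle\sum_{\rm dimers}h_D\Big\rangle+\langle N_*\rangle\le Cs^4I.\tag{27}$$

## 4. Upper bound on the free energy

We start from the ideal mixture, remove close triples, and convert the remaining particles into atoms by an isometry. In this section $r_0=s^2$.

**One close pair.** Fix $\delta>0$ and a real, smooth, compactly supported $\xi$ with $Q(F_\infty+\xi)\le g+\delta$. Let $\phi_s$ be a normalized smooth truncation of $\phi$ to $|r|<s$.

For a function $\psi(z)$, which is even in the dimer–dimer case, define $\mathcal N\psi$ as follows. In (3), replace $\phi$ by $\phi_s$ and multiply each term by $\psi$ of the corresponding relative vector. The map $\mathcal N$ is isometric on functions supported in $|z|>10s$.

To reach such functions we use a radial shift, as in the unitary correlation method [20]. Take a smooth $\kappa_0:[10s,\infty)\to[0,\infty)$ with $\kappa_0(10s)=0$, $1\le\kappa_0'\le2$, $|\kappa_0''|\le C$, and $\kappa_0(t)=t$ for $t\ge40s$. Put

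$$(\mathcal J\psi)(z)=\frac{\kappa_0(|z|)}{|z|}\,\kappa_0'(|z|)^{1/2}\,\psi\Big(\kappa_0(|z|)\frac z{|z|}\Big)\mathbf 1(|z|>10s).$$

On the ball $|z|<r_0$ this map is an isometry of $L^2$. By Hardy's inequality, its norm on $H^1$ is at most $s^C$.

Let $\Omega$ be the union of $\{\mathsf d\le r_0/2\}$ and the part of the channel with $|z|<r_0$. On $\Omega$ put

$$F_1=\mathcal N1+\xi+t_0\,\mathcal N\chi(|z|/r_0),$$

where $\chi\ge0$ is a fixed smooth bump supported in $[1/8,1/4]$. At $t_0=0$ we have $\|F_1\|^2-\|\mathcal{NJ}1\|^2=O(s^3)$. A choice $t_0=O(s^3/r_0^3)$ makes this difference zero. It costs an energy $O(t_0^2r_0)=o(1)$.

The real function $v=F_1-\mathcal{NJ}1$ is supported in $\mathsf d\le r_0/3$. It satisfies $\|v\|_{H^1}\le s^C$, and $\|v\|\ge c$ because $\mathcal{NJ}1$ vanishes for $\mathsf d<8s$. The reflection in $v$ takes $\mathcal{NJ}1$ to $F_1$. Thus

$$\mathcal I=\Big(1-2\frac{|v\rangle\langle v|}{\|v\|^2}\Big)\mathcal{NJ}$$

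is an isometry from the ball into $L^2(\Omega)$, with $\mathcal I1=F_1$. Its $H^1$ norm is at most $s^C$, and it coincides with $\mathcal N$ for $|z|>r_0/2$.

Let $\Delta(\psi)$ be the energy form of $K$ on $\Omega$, evaluated at $\mathcal I\psi$, minus the relative kinetic energy of $\psi$ in the ball. Then $|\Delta(\psi)|\le s^C\|\psi\|_{H^1}^2$. Integration by parts gives $\Delta(1)=Q(F_\infty+\xi)+o(1)$. Splitting $\psi$ into its mean and a remainder, and using Poincaré's inequality, we find

$$\Delta(\psi)\le\frac{g+2\delta}{4\pi r_0^3/3}\int_{|z|<r_0}|\psi|^2+s^C\int_{|z|<r_0}|\nabla\psi|^2.\tag{28}$$

For two atoms of species 1 we take $\mathcal I$ to be the identity. Their relative wave function is odd, so (28) holds without the first term.

**Removal of triples.** Let $\Gamma_0$ be the quasi-free state of the ideal mixture, with the bosonic zero mode in a coherent state of density $n_0$. Its free energy density tends to $f_0(T)$. By Wick's theorem, as $L\to\infty$ its pair densities obey

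$$\rho^{(2)}_{fb}=n_fn_b,\qquad\rho^{(2)}_{bb}\le2n_b^2-n_0^2 .\tag{29}$$

Its triple densities are $O(n^3)$. Its pair densities weighted with the kinetic energy of one member are $O(n^{8/3})$.

Assign to each particle a Lipschitz angle that falls from $\pi/2$ to 0 as the distance to its second nearest neighbour goes from $10r_0$ to $20r_0$. As in (24), transfer the particle to a second Fock space with amplitude equal to the sine of this angle. Then trace out that space. In the resulting state $\Gamma_1$, no particle has two others within $10r_0$.

The localization error in the kinetic energy and the mean number of removed particles are both at most $s^Cn^3\mathcal V$. The removed particles have kinetic energy at most $Cn^{5/3}\mathcal V$. We use the Gibbs inequality

$$S\le\langle\mathcal A\rangle+\ln{\rm Tr}\,e^{-\mathcal A},\tag{30}$$

with $\mathcal A$ equal to their kinetic energy plus $s$ times their number. It bounds their entropy by $Cn^{5/3}\mathcal V$. By subadditivity, the ideal free energy of $\Gamma_1$ is at most $(f_0+Cn^{7/3})\mathcal V$.

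**The atomic trial state.** Consider configurations that split into single particles, mutually more than $r_0$ apart, and pairs of separation below $r_0$. Require the centre of mass of each pair to be more than $5r_0$ from all other centres. These configurations contain the support of $\Gamma_1$, with a margin in the last condition. For each splitting, they form the product of a domain for the centres and of balls for the relative coordinates.

Apply $\mathcal I$ to every pair, attach $\phi_s$ to every single dimer, and antisymmetrize over the assignments of atomic labels to the clusters. The splitting can be recovered from the atomic configuration. Indeed, link atoms closer than $2r_0$. The former pairs are exactly the connected components that have the composition of a pair and lie in the corresponding $\Omega$. Different splittings and assignments thus have disjoint supports. The map is therefore an isometry and preserves entropy.

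The image of an $H^1$ function is in $H^1$, because $\mathcal I=\mathcal N$ near $|z|=r_0$. Different clusters do not interact, and the kinetic energy of their centres is unchanged. So, up to a negligible amount per particle, $\langle K\rangle$ equals the kinetic energy of $\Gamma_1$ plus the sum of $\Delta$ over close pairs.

Removing particles does not increase the number of close pairs. It increases their kinetic energy by at most the localization error. Hence the last term of (28) contributes at most $s^Cn^{8/3}\mathcal V$. By (29), the trial state satisfies

$$\mathcal F/\mathcal V+E_b\langle N_2\rangle/\mathcal V\le f_0+g_{ad}n_fn_b+\tfrac12g_{dd}(2n_b^2-n_0^2)+C\delta n^2+o(n^2).\tag{31}$$

To obtain the prescribed densities exactly, repeat the construction at the four points $([n_f\pm n^{5/2}]_+,[n_b\pm n^{5/2}]_+)$. The four resulting density pairs lie in the four closed quadrants around $(n_f,n_b)$. A mixture of these states therefore has the required densities. The right side of (31) changes by $o(n^2)$, and its left side is convex in the state. Since $\delta$ is arbitrary, the upper bound in (8) follows.

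## 5. Lower bound on the free energy

By section 4, it suffices to consider states with

$$\mathcal F(\Gamma)\le(-E_bn_b+f_0+Cn^2)\mathcal V.\tag{32}$$

Averaging over translations does not increase $\mathcal F$, so we take $\Gamma$ to be translation invariant. After applying (24), let $\Gamma'$ be the reduced state of the unpaired atoms of species 1 and the dimers in the internal state $\phi_D$. Let $\Gamma''$ be the reduced state of all other particles, which we call *residual*. Then $S(\Gamma)\le S(\Gamma')+S(\Gamma'')$.

**Preliminary estimates.** By (26) and (27), the total kinetic energy of the particles is at most $Cs^4E$. So is the number of residual particles, because the second eigenvalue of $h_D$ is at least $c$.

Apply (30) to $\Gamma''$ with the one-particle operator $s(1+p^2+h_D)$, omitting $h_D$ for atoms. Apply it to $\Gamma'$ with $1+n^{-2/3}s^{-5}p^2$. This gives

$$S(\Gamma'')\le Cs^5E+\text{negligible}\cdot\mathcal V,\qquad S(\Gamma')\le Cn^{-2/3}s^{-1}E+s^Cn\mathcal V.$$

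Inserting these bounds into (13) and (32), we find

$$E+\langle N_{\rm res}\rangle\le s^Cn^{5/3}\mathcal V,\qquad TS(\Gamma'')=o(n^2)\mathcal V.\tag{33}$$

Next, fix all particles except one dimer, and divide space into the Voronoi cells of the fixed particles. Along each ray from the centre of a cell, $\Phi(t)$ vanishes for $t<1$. Hence

$$|\Phi(t)|^2\le(1+t/\ell)\int u\,|\partial_{t'}\Phi|^2\,t'^2dt'.$$

Put $G(t)=t^{-3}(1+t/\ell)^{-1}\mathbf 1(t\le\lambda)$. Integration and (27) give

$$\Big\langle\sum_{\rm dimers}G(\varrho_q)\Big\rangle\le\ln\lambda\,\sum_q\int u_q|\nabla_q\Phi|^2\le Cs^5I.\tag{34}$$

**Kinetic energy.** Let $0\le\Pi\le1$ be a smooth function of $\lambda|p|$, equal to 1 for $\lambda|p|\le1$ and to 0 for $\lambda|p|\ge2$. Put $\kappa=s^{-5}$ and $\epsilon(p)=p^2[(1-\kappa)\Pi+\kappa]$.

In $\langle\Pi\nabla_q\Phi,\nabla_q\Phi\rangle$, split the second factor with $1=(1-u_q)+u_q$ and apply the Cauchy–Schwarz inequality to each part. The result is

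$$\langle\Phi,\epsilon(p_q)\Phi\rangle\le\int(1-u_q+2\kappa u_q)|\nabla_q\Phi|^2+\kappa^{-1}\int u_q|\Pi\nabla_q\Phi|^2.\tag{35}$$

By (27), the terms with $2\kappa u_q$ sum to at most $CI/s$.

For the last term, note that the kernel of $\Pi\nabla$ is bounded by $C\lambda^{-1}k_\lambda$, where $k_\lambda(x)=\lambda^{-3}(1+|x|/\lambda)^{-4}$ is periodized. Thus

$$\int u_q|\Pi\nabla_q\Phi|^2\le C\lambda^{-2}\int(k_\lambda*u_q)|\Phi|^2 .$$

Divide the torus into cubes of side approximately $\lambda$, containing $N_Q$ particles each. Suppose a cube and its neighbours contain $k$ particles. The part of the cube within $t\le\lambda$ of a particle has volume at most $Ckt^3$. So the average of $u_q$ over the cube is at most $C\ell\lambda^{-2}(1+k)^{2/3}$. Hölder's inequality gives

$$\sum_q\int u_q|\Pi\nabla_q\Phi|^2\le C\ell\lambda^{-4}\Big\langle\sum_QN_Q^{5/3}\Big\rangle.\tag{36}$$

The kinds of particles can be treated separately in (36). In a Neumann cube, $k\ge1$ like fermions have kinetic energy at least $c\lambda^{-2}(k-1)^{5/3}$. By (33), the unpaired atoms therefore contribute at most $Cn\mathcal V$ to the expectation.

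For dimers, subdivide the cube into at most $N_Q/2$ equal cells. If $N_Q$ is large, at least half of the dimers share a cell and have $\varrho_q\le C\lambda N_Q^{-1/3}$. Hence $N_Q^{5/3}\le CN_Q+C\lambda^2\sum_{q\in Q}\varrho_q^{-2}$.

Finally, distinguishing $t\le\lambda s^{-6}$ from $t>\lambda s^{-6}$, we have

$$\kappa^{-1}\ell\lambda^{-2}t^{-2}\le2s^{-7}G(t)+s^{17}\ell\lambda^{-4},\qquad \ell\lambda^{-4}=n^{1.01}.$$

By (34), the last terms of (35) thus sum to at most $Cs^{-2}I+o(n^2)\mathcal V$.

Let $\mathcal T$ be the sum of $\epsilon(p_q)/2m_q$ over the particles of $\Gamma'$. Equations (13), (26), (33) and (35) yield

$$\mathcal F(\Gamma)+E_bn_b\mathcal V\ \ge\ \langle\mathcal T\rangle-TS(\Gamma')+(1-C/s)I-o(n^2)\mathcal V.\tag{37}$$

**Comparison with the ideal mixture.** Take the ideal chemical potentials at the densities $n_f+n^3$ and $n_b+n^3$, and lower the bosonic one by $n^2$. Both are $O(sn^{2/3})$. These adjustments change the ideal free energy density by $o(n^2)$ and the thermal densities by $o(n)$.

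The replacement of $p^2$ by $\epsilon(p)$ has a negligible effect, since $\kappa\lambda^{-2}$ exceeds $sn^{2/3}$ by a power of $n$. By (33), the densities of $\Gamma'$ differ from $n_f,n_b$ by at most $s^Cn^{5/3}$. The Gibbs variational principle therefore gives

$$\langle\mathcal T\rangle-TS(\Gamma')\ge\big(f_0(T)-o(n^2)\big)\mathcal V.\tag{38}$$

Put $T'=\max\{T,n^{5/6}\}$. Let $\Gamma_*$ be the Gibbs state of $\mathcal T$ at temperature $T'$, with chemical potentials chosen in the same way. The ideal entropy density at temperature $t$ is at most $C(tn^{1/3}+t^{3/2})$, so $f_0(T)-f_0(T')\le Cn^2$. Using $S(\Gamma')\ge0$, we conclude from (32), (37) and (38) that

$$I\le Cn^2\mathcal V,\qquad S(\Gamma'|\Gamma_*)\le Cn^2\mathcal V/T'\le Cn^{7/6}\mathcal V,\tag{39}$$

where $S(\cdot|\cdot)$ is the relative entropy. The bosonic occupation numbers $\gamma_*$ of $\Gamma_*$ satisfy $\int|\gamma_*-\gamma_T|\,dp=o(n)$. When $T<T'$, both thermal densities are themselves $o(n)$.

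**Interaction energy.** Let $\mathcal C$ be a set of three or four atoms with one of the compositions in (3), and let $Z$ be its centre of mass. Let $\chi_{\mathcal C}$ rise linearly from 0 to 1 as the distance from $Z$ to the other atoms goes from $5R$ to $6R$.

In any configuration, the sets with $\chi_{\mathcal C}w>0$ are disjoint and far apart. Each particle formed from their atoms has $u_q\ge w$. Since $U$ is additive and nonnegative,

$$I\ge\sum_{\mathcal C}\int\chi_{\mathcal C}\,w\,\mathcal E_{\mathcal C}(\Psi),$$

where $\mathcal E_{\mathcal C}$ is the density (12) of the atoms in $\mathcal C$.

The density $\mathcal E_{\mathcal C}$ differs from the one in (21), taken at fixed $Z$, by

$$\frac{|\nabla_Z\Psi|^2-A_{\mathcal C}\cdot\nabla_Z|\Psi|^2}{2M_{\mathcal C}},\qquad A_{\mathcal C}=\sum_{\alpha\in\mathcal C}A_\alpha ,$$

where $M_{\mathcal C}$ is the total mass. The vector $A_{\mathcal C}$ does not depend on $Z$ and is bounded by $CsU(\mathcal C)$. Drop the first term and integrate the second by parts. The total error is at most $CsI/R$.

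Let $P_{ad}$ count the dimers that have exactly one other particle within $8R$, that particle being an atom of species 1 at relative position in $\mathcal S$. Let $2P_{dd}$ be the same count with a dimer as the neighbour. Adding or removing a particle changes these counts by a bounded amount. By (27) and (33), residual particles and dimers with $|r|\ge s$ affect their means by at most $s^Cn^{5/3}\mathcal V=o(n^2R^3)\mathcal V$. We may thus evaluate the counts in $\Gamma'$, and (21) gives

$$I\ge\frac{[g_{ad}-o(1)]_+\langle P_{ad}\rangle+[g_{dd}-o(1)]_+\langle P_{dd}\rangle}{|\mathcal S|}-o(n^2)\mathcal V.\tag{40}$$

**Distribution of positions.** Relative entropy decreases under measurement, so the bound (39) also holds for the laws of the particle positions.

In $\Gamma_*$ the fermions form a determinantal process with a continuous Hermitian kernel. Such a process is negatively associated [21]. In particular, if nonnegative functions of the numbers of points in disjoint regions are all increasing, or all decreasing, the mean of their product is at most the product of their means.

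The bosonic part of $\Gamma_*$ is a Gaussian mixture of coherent states. Its positions are therefore Poisson with intensity $|\Theta(x)|^2$, where $\Theta$ is the complex Gaussian field with covariance $\gamma_*$. Attach a field $\Theta$ to the positions of $\Gamma'$ as well, using the conditional law of $\Theta$ given the boson positions in $\Gamma_*$. This leaves the relative entropy unchanged. By the chain rule, $Cn^{7/6}\mathcal V$ then bounds three relative entropies: that of $\Theta$, that of the dimers given $\Theta$, and that of the atoms given both.

Suppose $Y$ is a sum of indicators which, under the conditional reference law, are independent, or are monotone in the sense just described. Then $\ln\mathbb E_*e^{\pm tY}\le(\pm t+t^2)\mathbb E_*Y$ for $0<t\le1$. The entropy inequality with $t=1/s$ gives

$$\big|\langle Y\rangle-\langle\mathbb E_*Y\rangle\big|\le s^{-1}\langle\mathbb E_*Y\rangle+Csn^{7/6}\mathcal V.\tag{41}$$

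The last term is $o(n^2R^3)\mathcal V$, because $n^2R^3=n^{1.15}s^{-3}$.

Divide the torus into cubes of side approximately $b$. Let $Y_1$ count the cubes with exactly one dimer, lying at least $9R$ from the boundary. Let $Y_2$ count the cubes with exactly two dimers, both at least $8R$ from the boundary and with separation in $\mathcal S$.

By (34) and (39), the mean number of dimers that share a cube is at most $Cs^5n^2b^4\ell^{-1}\mathcal V=Cs^5n^{1.03}\mathcal V$. By translation invariance, the boundary layers hold a fraction $O(R/b)$ of the dimers. Thus

$$\langle Y_1\rangle=(n_b+o(n))\mathcal V.\tag{42}$$

Now condition on the dimers. The reference fermions have density $n_f+o(n)$, and their pair density is at most its square. The reference probabilities of the following events are therefore:

- no atom in a given cube: $1-o(1)$;
- at least one atom in a translate of $\mathcal S$: $(n_f+o(n))|\mathcal S|$;
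- at least two atoms in a ball of radius $8R$: $O(n^2R^6)$.

A cube counted by $Y_2$ contributes to $P_{dd}$ if the first event occurs. A cube counted by $Y_1$ contributes to $P_{ad}$ if the second event occurs around its dimer and the third does not. Applying (41) to the three counts, we obtain

$$\langle P_{ad}\rangle\ge|\mathcal S|\mathcal V\big(n_fn_b-o(n^2)\big),\qquad\langle P_{dd}\rangle\ge(1-o(1))\langle Y_2\rangle-o(n^2)|\mathcal S|\mathcal V.\tag{43}$$

**The exchange term.** It remains to prove that

$$\langle Y_2\rangle\ge\tfrac12|\mathcal S|\mathcal V\big(2n_b^2-n_0^2-o(n^2)\big).\tag{44}$$

It is enough to argue along sequences $n\to0$ on which $n_b/n\to\bar n_b$ and $n_0/n\to\bar n_0$. Put $v=\bar n_b-\bar n_0$.

Let $x$ be uniform on the torus and $z$ uniform in $\mathcal S$. From now on, $\mathbb E$ includes these averages. Set

$$a=|\Theta(x)|^2/n,\qquad a'=|\Theta(x+z)|^2/n .$$

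Let $\varpi=\exp(-\int_Q|\Theta|^2)$ if $x$ lies at least $9R$ inside its cube $Q$, and let $\varpi=0$ otherwise. The Poisson probabilities, together with (41) and (42), give

$$\mathbb E[\varpi a]\to\bar n_b,\qquad \frac{2\langle Y_2\rangle}{n^2|\mathcal S|\mathcal V}\ge(1-o(1))\,\mathbb E[\varpi aa']-o(1).\tag{45}$$

The estimate (41) also holds for a Poisson variable. Applied to the total number of dimers, it gives $\mathbb Ea\le C$. Since $nb^3\to0$, it follows that $\varpi\to1$ in probability.

Talagrand's inequality [22] states that a measure with relative entropy $S$ with respect to a standard Gaussian product measure can be coupled to it with mean squared distance at most $2S$. We have $\gamma_*^{-1}\ge\kappa p^2/(2MT')$. So we can write $\Theta=\Theta_0+\Theta_1$, where $\Theta_0$ has the reference law and

$$\mathbb E\|\nabla\Theta_1\|^2\le Cs^5n^{11/6}\mathcal V,\qquad\mathbb E\|\nabla\Theta_0\|^2\le Cn^{5/3}\mathcal V.\tag{46}$$

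In particular, $\delta_z=(\Theta(x+z)-\Theta(x))/\sqrt n$ tends to zero in mean square. Along a subsequence, $(\Theta_0(x),\Theta_1(x))/\sqrt n$ converges in law to a pair $(Z_0,Z_1)$ with finite second moments. Here $Z_0$ is a circular complex Gaussian variable with $\mathbb E|Z_0|^2=v$.

The variables $Z_0$ and $Z_1$ are independent. To see this, shift $x$ by a vector $y$ with $|y|\le n^{-3/8}$. By (46), the mean square change of $\Theta_1(x)/\sqrt n$ is at most $Cs^5n^{1/12}\to0$. The covariance of $\Theta_0$ at distance $|y|$ is at most $CT'/|y|$, up to a negligible term. Hence the average over $y$ of any bounded Lipschitz function of $\Theta_0(x+y)/\sqrt n$ has variance tending to zero. Since $x$ is uniform, expectations of products of such functions of the two fields factorize in the limit.

For a constant $k\ge0$, the inequality $a\le2a'+2|\delta_z|^2$ implies

$$\varpi a(a'-k)\ge-2k^2-2k|\delta_z|^2 .$$

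Fatou's lemma therefore applies. With the first relation of (45), it gives

$$\liminf\mathbb E[\varpi aa']\ge\mathbb E\big[|Z_0+Z_1|^4-k|Z_0+Z_1|^2\big]+k\bar n_b .$$

Choose $k=4v+2\bar n_0$. By independence, the right side equals

$$2v^2+4v\bar n_0+\bar n_0^2+\mathbb E\big(|Z_1|^2-\bar n_0\big)^2\ \ge\ 2\bar n_b^2-\bar n_0^2 .$$

This proves (44). Equations (37), (38), (40), (43) and (44) give the lower bound in (8).

## 6. Condensate density and zero temperature

**Condensate.** Let $\Gamma$ satisfy (32). The function $\mathcal G$ is unchanged by averaging $\Gamma$ over translations, so the estimates of section 5 apply. Let $\gamma'(p)$ be the occupation numbers of the dimers in $\Gamma'$.

Put $p_1=n^{0.41}$ and $t=n^{0.16}$. For $|p|>p_1$ we have $t\gamma_*(p)\le CtT'/p_1^2\to0$. Apply the entropy inequality to $t$ times the sum of the occupation number operators with $|p|>p_1$, each taken with the sign of $\gamma'-\gamma_*$. By (39),

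$$\sum_{|p|>p_1}|\gamma'-\gamma_*|\le\frac{Cn^{7/6}\mathcal V}t+Ct\sum_{|p|>p_1}\gamma_*(1+\gamma_*)=o(n)\mathcal V .$$

We also have $\sum_p\gamma'=(n_b+o(n))\mathcal V$ and $\sum_{|p|\le p_1}\gamma_*=o(n)\mathcal V$. So the dimers with $|p|\le p_1$ have density $n_0+o(n)$. Since $p_1n^{-2/5}\to0$, the function $\mathcal V^{-1}\sum_p\gamma'(p)e^{ipX}$ has the form (9).

It remains to compare this function with the atomic quantity (7). We have $\mathcal V\mathcal G(X)=\sum_{i,j}\langle O_{ij}\rangle$, where $O_{ij}$ projects the pair $(i,j)$ onto $\phi_D$ and translates it by $X$. The operator $O_{ij}$ has a nonnegative kernel and norm one.

The sum $\sum_p\gamma'(p)e^{ipX}$ is the same expression with the kernel between configurations $\mathsf c,\mathsf c'$ multiplied by $\sum_{\mathcal M\ni(i,j)}e_{\mathcal M}(\mathsf c)e_{\mathcal M}(\mathsf c')$. This factor lies in $[0,1]$. It equals 1 if the pair is regular in both configurations.

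By (15), (16) and (39), the mean number of nonregular pairs with $|x_i-y_j|\le2s$ is at most $Cs^3\langle N_*+W\rangle\le s^Cn^2\mathcal V$. There are at most $N_2$ regular pairs. By the Cauchy–Schwarz inequality, the two expressions differ by at most $s^Cn^{3/2}\mathcal V$. This proves (9) and completes the proof of the theorem.

**Zero temperature.** At $T=0$ we have $n_0=n_2$, and (8) gives the ground state energy density

$$\mathcal E_0=-E_bn_2+\frac{3(6\pi^2)^{2/3}}{10m_1}(n_1-n_2)^{5/3}+g_{ad}(n_1-n_2)n_2+\frac{g_{dd}}2n_2^2+o(n^2).\tag{47}$$

This agrees through order $n^2$ with the diagrammatic result of [10]. In the symmetric case $n_1=n_2$, only the first and last displayed terms remain.

The coupling constants of [4] are $\int(\nu_{11}+\nu_{12})$ and $\int(\nu_{11}+\nu_{22}+2\nu_{12})$. They follow from (5) by putting $\xi=0$ and discarding the exchange terms. If the like-atom repulsion grows at fixed range, these integrals diverge. The constants (5) stay bounded, because the trial function may be chosen to vanish on the repulsive cores. The two sets of constants can thus differ by an arbitrarily large factor.

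By (16) and (39), the atoms of species 2 with no partner within $s/4$ have density $O(n^2)$. Hence only the excess species can have a Fermi sea of density comparable to $n$. The coexistence of two Fermi seas with a condensate found in [4] concerns a molecular level above the two-atom threshold, which is a different regime from the true bound state considered here.

## 7. Conclusion

We have derived the free energy of a dilute two-species Fermi gas with heteronuclear bound states from the atomic Hamiltonian, with an error $o(n^2)$. For all masses and populations, the gas behaves to this order as a Bose–Fermi mixture with the exact three- and four-body couplings. The result is uniform from zero temperature through the condensation temperature. The pair correlation function identifies the condensate density and its temperature dependence, which addresses, for true bound states, the question raised in [4].

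Three problems remain outside the proof. Condition (2) excludes the purely resonant zero-range model, for which a substitute for the pointwise bound (16) is needed. Equation (9) establishes coherence up to distances $n^{-2/5}$, and does not establish order at infinite distance. Finally, the terms of order $n^{7/3}$ and $n^{5/2}$ predicted in [9, 10] lie beyond the accuracy of (8).
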